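\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\bigO}{\mathcal O}
\newcommand{\br}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Point charges and fractional statistics]{On point charges in Coulomb systems and fractional statistics of Laughlin quasi-holes}
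\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We insert finitely many point charges in the bulk of a planar Coulomb gas. The inverse temperature $\beta>0$ is arbitrary, and the droplet may have spectral gaps, outposts and singular boundary points.

We prove that the gas cancels the Coulomb interaction between the charges up to a bounded error, uniformly in their positions and in the number of particles. In every thermodynamic limit, the error tends to a constant as the charges separate.

For $\beta=2m$ this is the screening property from which Arovas, Schrieffer and Wilczek predicted that the quasi-holes of the Laughlin state are anyons. We deduce, for every $m$, that a quasi-hole carries charge $1/m$ and that an exchange of two quasi-holes produces the statistical phase $\pi/m$, when the Berry phase is averaged over neighbouring paths.

The proofs rest on a local law obtained from Lagrange polynomials and the minimum principle, and on a limit Ward identity which holds for all $\beta$ and on all scales.
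\end{abstract}

\maketitle

\section{Introduction}

The fluctuations of a Coulomb gas describe its response to a small change of the external potential. For $\beta=2$ and smooth perturbations, Ameur and Cronvall \cite{AC} compute this response for a class of disconnected droplets, using orthogonal polynomials and the limit Ward identities of \cite{AHM}. Their comments touch on two subjects outside that framework: other values of $\beta$, and the insertion of point charges.

Taken together, these two subjects contain an old problem. The squared modulus of Laughlin's wave function at filling $1/m$ is a Coulomb gas at $\beta=2m$, and its quasi-holes are point charges in that gas \cite{La}. Halperin \cite{H} and Arovas, Schrieffer and Wilczek \cite{ASW} argued in 1984 that quasi-holes are neither bosons nor fermions: exchanging two of them produces the phase $\pi/m$. The derivation assumes that the gas screens the charges. For $m=1$, where the statistics is not fractional, this can be verified by determinantal formulas \cite{LLR}. We know of no proof for $m\ge2$. The problem is recalled in \cite[Section 1.2]{LLZ}, where it is noted that it requires more precision than the estimates obtained there.

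In this paper we prove screening of point charges for every $\beta>0$ and derive the fractional charge and statistics from it. We assume nothing about decay of correlations.

\subsection{Coulomb gas ensembles}
Let $Q:\C\to\R\cup\{+\infty\}$ be lower semicontinuous, finite on a set of positive capacity, and such that $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Let $S$ be the droplet, that is, the support of the equilibrium measure \cite{ST}. Our only further assumption is that \emph{$Q$ is $C^\infty$ and strictly subharmonic in a neighbourhood of $S$}. In particular, spectral gaps and outposts in the sense of \cite{AC} are allowed.

We magnify the plane by the factor $\sqrt n$, so that neighbouring particles are at distance of order one. Put
$$V(x)=\tfrac n2\,Q(x/\sqrt n),\qquad \Sigma=\sqrt n\,S,\qquad \rho=\tfrac1{2\pi}\Delta V\cdot\mathbf 1_\Sigma .$$
The function $\rho$ has integral $n$. On $\Sigma$ it lies between two positive constants, and $|\nabla^j\rho|\le C_jn^{-j/2}$ in the interior. For fixed $\beta>0$, the Coulomb gas is the probability measure
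$$d\Prob_n\propto\prod_{i<j}|x_i-x_j|^\beta\prod_{j=1}^ne^{-\beta V(x_j)}\,dx_j .$$
We write $\nu=\sum_j\delta_{x_j}$ and $\mu=\nu-\rho$, and we introduce the random potential
$$\Phi(x)=\int\log|x-y|\,d\mu(y).$$

\subsubsection*{General notation}
We use the ordinary Laplacian $\Delta$ and Lebesgue measure $dx$. The disc with centre $x$ and radius $r$ is $B(x,r)$, and $\lambda B$ is the concentric dilate of a disc $B$. We write $\mu(u)=\int u\,d\mu$ and $\kappa=\frac1\beta-\frac14$. Throughout, $K$ is a compact connected subset of $\Int S$, and $n$ is sufficiently large.

\subsection{Screening of point charges}
Fix $\gamma_1,\dots,\gamma_k>0$. For $w\in\C^k$ let
$$Z_n(w)=\E_n\exp\sum_{a=1}^k\gamma_a\Phi(w_a).$$
Up to explicit one-body factors, this is the partition function of the gas with charges $\gamma_a/\beta$ fixed at the points $w_a$. It omits the Boltzmann factor $\prod_{a<b}|w_a-w_b|^{\gamma_a\gamma_b/\beta}$ of the charges themselves. Screening means that $Z_n$ cancels this factor.

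\begin{thm}\label{t1}
For every $\beta>0$ there are numbers $c_n>0$ and a constant $C$ independent of $n$ such that, for all $w\in(\sqrt nK)^k$,
$$C^{-1}\le c_n^{-1}Z_n(w)\prod_{a<b}(1+|w_a-w_b|)^{\gamma_a\gamma_b/\beta}\le C .$$
\end{thm}

In the thermodynamic limit the cancellation becomes exact at large distances.

\begin{thm}\label{t2}
Let $\beta>0$ and $z_0\in\Int K$. The functions
$$w\mapsto c_n^{-1}Z_n(\sqrt nz_0+w_1,\dots,\sqrt nz_0+w_k)$$
form a precompact sequence for locally uniform convergence on $\C^k$. For every limit point $Z_\infty$ there is $c_\infty\in(0,\infty)$ such that
$$Z_\infty(w)=(c_\infty+o(1))\prod_{a<b}|w_a-w_b|^{-\gamma_a\gamma_b/\beta}\qquad\text{as }\ \min_{a<b}|w_a-w_b|\to\infty .$$
\end{thm}

\subsection{Linear statistics and fractional charge}
Let $\Prob_n^w$ have density $Z_n(w)^{-1}\exp\sum_a\gamma_a\Phi(w_a)$ with respect to $\Prob_n$. Fix a real smooth function $u$ supported in the unit disc, and put $u_R(y)=u((y-x)/R)$.

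\begin{thm}\label{t3}
Let $\beta>0$. There is $c>0$ such that
\begin{align*}
\log\E_n^we^{t\mu(u_R)}={}&-\frac t\beta\sum_a\gamma_au_R(w_a)+\frac{t\kappa}{2\pi}\int u_R\,\Delta\log\rho\\
&+\frac{t^2}{4\pi\beta}\int|\nabla u|^2+\bigO(R^{-1/50}),
\end{align*}
uniformly for bounded real $t$, for $x,w_1,\dots,w_k\in\sqrt nK$, and for $1\le R\le c\sqrt n$.
\end{thm}

Without charges this is the central limit theorem of \cite{LS,BBNY,S}. For $\beta=2$ the mean and variance are the bulk terms in \cite{AC,AHM}. The first term says that exactly $\gamma_a/\beta$ particles are expelled from the vicinity of $w_a$. The whole distribution is translated, so this fractional number does not arise from a mixture of integer deficits.

\subsection{Fractional statistics}
Let $m,q_1,\dots,q_k$ be positive integers. The Laughlin state with quasi-holes of multiplicities $q_a$ at the points $w_a$ is
$$\Psi_w(x_1,\dots,x_n)=\prod_{a,j}(x_j-w_a)^{q_a}\prod_{i<j}(x_i-x_j)^m\prod_je^{-mV(x_j)}.$$
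A constant magnetic field corresponds to $Q(z)=|z|^2$. We take $\beta=2m$ and $\gamma_a=2q_a$. Then $|\Psi_w|^2$ is proportional to the density of $\Prob_n^w$, and by Theorem \ref{t3} the quasi-hole at $w_a$ has charge $q_a/m$. For $w\in\Sigma^k$ we have
$$\|\Psi_w\|^2=\mathrm{const}\cdot Z_n(w)\exp\sum_a2q_aV(w_a).$$

A \emph{braid} is a smooth path $\br:[0,1]\to\C^k$ with distinct coordinates such that $\br(1)=\Pi\br(0)$, where $\Pi$ is a permutation matrix preserving the multiplicities. Since $\Psi_w$ is holomorphic in $w$, the Berry phase along a braid in $\Sigma^k$ is, up to a sign convention,
$$\int_\br\im\frac{\langle\Psi_w|d\Psi_w\rangle}{\|\Psi_w\|^2}=\int_\br\im\partial\sum_a2q_aV(w_a)+\Theta_n(\br),\qquad \Theta_n(\br):=\int_\br\im\partial\log Z_n .$$
The first term is the Aharonov--Bohm phase. It equals $2\pi q_a\int_D\rho$ when $w_a$ runs once around a domain $D$. The prediction of \cite{ASW} is that, for large braids, the \emph{statistical phase} $\Theta_n(\br)$ is close to the topological invariant
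$$\Theta_*(\br)=-\frac1m\sum_{a<b}q_aq_b\int_\br d\arg(w_a-w_b).$$
For the exchange of two simple quasi-holes, $\Theta_*=-\pi/m$.

We write $x+R\br$ for the braid with coordinates $x+R\br_a$. To average over neighbouring braids, fix a smooth path of unitary matrices $W(t)$ from the identity to $\Pi$, and put $\br_\xi(t)=\br(t)+W(t)\xi$. Fix also a smooth probability density $\varpi$ on $\C^k$, supported in a closed ball about $0$ so small that all the $\br_\xi$ are braids. Set
$$\overline\Theta_n(x,R)=\int\Theta_n(x+R\br_\xi)\,\varpi(\xi)\,d\xi .$$

\begin{thm}\label{t4}
Let $m\ge1$, let $\br$ be a braid, and suppose that $K$ has nonempty interior. There is $c>0$ such that the following statements hold.

\smallskip
\noindent{\rm(a)} Suppose that $\br(t)=e^{i\theta t}\br(0)$ is a rigid rotation, for instance an exchange, or one quasi-hole circling another. Then, with $C$ independent of $n$,
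$$\Bigl|\int_{R_1}^{R_2}\bigl(\Theta_n(x+R\br)-\Theta_*(\br)\bigr)\frac{dR}R\Bigr|\le C$$
for all $x\in\sqrt nK$ and $1\le R_1\le R_2\le c\sqrt n$.

\smallskip
\noindent{\rm(b)} For any braid, along every subsequence for which the functions in Theorem \ref{t2} converge,
$$\lim_{R\to\infty}\lim_{n\to\infty}\overline\Theta_n(\sqrt nz_0,R)=\Theta_*(\br).$$

\noindent{\rm(c)} For any braid and any $\eta>0$ there is $N$, independent of $n$, such that
$$\frac1{|K|}\int_K\bigl|\overline\Theta_n(\sqrt nz,R)-\Theta_*(\br)\bigr|\,dz\le\eta$$
for all but at most $N$ of the scales $R=2^j\in[1,c\sqrt n]$.
\end{thm}

\begin{rem}
We do not prove convergence of the phase along an individual path. Nor do we remove the subsequence in (b) or the exceptional scales in (c). Heuristically, such improvements depend on the thermodynamic phase of the gas, which is expected to freeze for large $\beta$. In a solid, $Z_n$ should have slowly decaying oscillations on the lattice scale, and a single path could detect them.
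\end{rem}

\begin{rem}
Theorem \ref{t1} also gives the algebraic off-diagonal order predicted by Girvin and MacDonald \cite{GM}. Let $Q=|z|^2$, so that $V=|x|^2/2$ for all $n$. Let $\mathsf D(x,y)$ be the one-body density matrix of the bosonic state $|\Psi|$, where $\Psi$ is the Laughlin state with $n+1$ particles and no quasi-holes. On $\Sigma^2$ it is a constant multiple of $Z_n(x,y)$ with $\gamma_1=\gamma_2=m$. Hence $\mathsf D(x,y)/\mathsf D(x,x)$ is bounded above and below by constant multiples of $(1+|x-y|)^{-m/2}$ on $(\sqrt nK)^2$.
\end{rem}

\subsection{Comments}
For $\beta=2$, asymptotics of Fisher--Hartwig type for $Z_n$ are due to Webb and Wong \cite{WW} for one charge and to Bourgade, Dubach, Hartung and Keles \cite{BDHK} for several. See also \cite{AKS,CL,LLR}. These works give more precise information than we do, at that one temperature.

For general $\beta$, the closest earlier results are those of Lambert, Lebl\'e and Zeitouni \cite{LLZ} and Peilen \cite{P}. They estimate exponential moments of regularized versions of $\Phi$, using the local laws of Armstrong and Serfaty \cite{AS} and the expansions of \cite{S}. Like them, we decompose the logarithm into contributions from different scales. Boursier and Lebl\'e \cite{BL} have recently proved the existence of a fluid phase; our arguments use no information about the phase. For lattice systems, anyonic braiding has been derived from the assumption of a gapped, topologically ordered ground state sector \cite{BBDF}.

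Several of our tools have precedents. The use of random Lagrange polynomials is due to Ameur \cite{A}. Thoma \cite{T1,T2} has used subharmonicity, random displacements and maximum principles to bound densities. The comparison with a paraboloid in Section \ref{s2} is the nondegeneracy argument for the obstacle problem \cite{Ca}. That the anisotropy term in Ward's identity is small is the central point of \cite{LS,BBNY,S}. Our proof of it, by sliding an ellipse along itself, appears to be new. The localized translations in Section \ref{s6} follow Fr\"ohlich and Pfister \cite{FP} and Lebl\'e \cite{Le}, who proved translation invariance of the infinite plasma. We prove all the Coulomb gas estimates that we need.

\subsection{Plan of this paper}
In Section \ref{s2} we bound the oscillation of $\Phi$ on every scale. In Section \ref{s3} we estimate the anisotropy. In Section \ref{s4} we derive the limit Ward identity and Theorem \ref{t3}. In Section \ref{s5} we express $Z_n$ through bounded local observables and prove Theorem \ref{t1}. Theorems \ref{t2} and \ref{t4} are proved in Sections \ref{s6} and \ref{s7}.

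\subsubsection*{Further notation}
Put $\alpha=1/50$ and $g(x)=-\log|x|$, so that $\Phi=-g*\mu$. We write
$$\langle F,h\rangle=\int F\,dh,\qquad (h,h')=\iint g(x-y)\,dh(x)\,dh'(y),$$
and $\iint_{\ne}$ denotes integration over $x\ne y$. Fix a smooth radial probability density $\varphi$ supported in the unit disc, and let
$$\varphi_{r,w}(x)=r^{-2}\varphi((x-w)/r),\quad \Phi_r=\Phi*\varphi_{r,0},\quad g_r=g*\varphi_{r,0},\quad g^r=g-g_r .$$
The function $g^r$ is nonnegative, vanishes for $|x|\ge r$, and has integral $Cr^2$. For $j\ge1$ we have $|\nabla^jg_r|\le C(r+|x|)^{-j}$ and $|\nabla^jg^r|\le C|x|^{-j}$. For a function $F$ on $\C$ or $\C^2$, put $\|F\|_*=\int\sup_{|y'-y|\le1}|F(y')|\,dy$.

\section{A local law for the potential}\label{s2}

\subsection{Perturbed ensembles}
Fix a large constant $A$. A \emph{bump of radius} $r\ge1$ is a real smooth function $b$, supported in a disc of radius $r$, with $|\nabla^jb|\le Ar^{-2-j}$ for $0\le j\le4$. If the disc has centre $y$, then
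\begin{equation}\label{bump}
|\nabla^j(g*b)(x)|\le C(r+|x-y|)^{-j},\qquad 1\le j\le3 .
\end{equation}
An \emph{admissible charge} $h$ is a sum of at most $A$ terms supported in $B(0,A\sqrt n)$, each of which is a bump or a point charge $\gamma\delta_w$ with $0\le\gamma\le A$. We let $\Prob^h$ be the probability measure proportional to $e^{\langle\Phi,h\rangle}\Prob_n$. Its density is proportional to $e^{-H}$, where
$$H=\beta\sum_{i<j}g(x_i-x_j)+\beta\nu(V)-\nu(f),\qquad f=-g*h .$$
In Sections \ref{s2}--\ref{s4} we write $\E=\E^h$. All constants are uniform in $n$ and in admissible $h$.

By Frostman's theorem \cite{ST}, for a suitable constant the function $\zeta=V+g*\rho-\mathrm{const}$ vanishes on $\Sigma$ and is nonnegative almost everywhere. Its Laplacian is bounded near $\Sigma$, so Harnack's inequality gives $\zeta\le C$ within distance $1$ of $\Sigma$. By the growth condition, $\zeta(x)\ge cn\log(|x|/\sqrt n)$ for $|x|\ge C\sqrt n$.

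Put $\Phi^{(j)}(x)=\Phi(x)-\log|x-x_j|$. This function does not depend on $x_j$. Given the other particles, $x_j$ has density proportional to $\exp(\beta\Phi^{(j)}-\beta\zeta+f)$.

\subsection{Deterministic estimates}
We remove the singularities of $\Phi$ by setting
$$\Phi^\sharp=\max(\Phi,\Phi^{(1)},\dots,\Phi^{(n)})=\Phi+\log_+\frac1{\min_j|\cdot-x_j|}.$$
This function is continuous when the particles are distinct, and $\Phi^\sharp(x_j)=\Phi^{(j)}(x_j)$. For $E\subset\C$ define
$$\Omega(E)=1+\sup_E\Phi^\sharp-\inf_E\Phi^\sharp .$$

Let $F$ be $\Phi$ or one of the $\Phi^{(j)}$. Since $\rho$ is bounded, on any disc of radius $3$ we can write $F$ as the logarithm of the modulus of a holomorphic function plus a function of bounded $C^1$-norm. The sub-mean inequality and Cauchy's estimate give
\begin{align}
F(y)&\le C+\frac1{2\pi}\int_0^{2\pi}F(y+re^{i\theta})\,d\theta,&& r\le2,\label{sub}\\
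|e^{F(y)}-e^{F(y')}|&\le C|y-y'|\sup_{B(y,2)}e^F,&&|y-y'|\le1.\label{lip}
\end{align}
If $|y-x_j|\le1$, then $\Phi^{(j)}\le\Phi$ on $\partial B(y,2)$. Therefore
\begin{equation}\label{sharp}
\Phi^\sharp(y)\le C+\frac1{2\pi}\int_0^{2\pi}\Phi(y+2e^{i\theta})\,d\theta .
\end{equation}

\begin{lem}\label{det}
Let $B$ be a disc, $B^+$ its $10$-neighbourhood, $\Omega=\Omega(B^+)$ and $M=\sup_{B^+}\Phi^\sharp$.
\begin{enumerate}
\item[(i)] If $\dist(y,B)\le5$, then $\int_{B(y,1)}|\Phi-M|\le C\Omega$. If $y\in B$, then $\nu(B(y,1))\le C\Omega$.
\item[(ii)] If $u$ is smooth, bounded, and harmonic outside $B$, then $|\mu(u)|\le C\Omega\|\Delta u\|_*$.
\item[(iii)] Let $G(x,y)$ be smooth and bounded with its derivatives. If $\Delta_xG=0$ for $x\notin B$ and $\Delta_yG=0$ for $y\notin B$, then $|\iint G\,d\mu\,d\mu|\le C\Omega^2\|\Delta_x\Delta_yG\|_*$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $M-\Phi\ge0$ on $B^+$. By \eqref{sharp}, its mean over $\partial B(y',2)$ is at most $C\Omega$ for $y'\in B(y,3)$. Integration in $y'$ gives the first bound in (i).

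For $u$ as in (ii), Liouville's theorem gives $\int\Delta u=0$ and $u=\mathrm{const}-\frac1{2\pi}g*\Delta u$. Since $\mu$ has total mass zero,
$$\mu(u)=\frac1{2\pi}\int(\Phi-M)\,\Delta u .$$
This proves (ii). Applied to a cutoff function supported in $B(y,2)$, it proves the second bound in (i). Applied in each variable in turn, it proves (iii).
\end{proof}

The next lemma follows at once from \eqref{lip} with $F=\Phi^{(j)}$.

\begin{lem}\label{discs}
Suppose that $\Phi^\sharp\le M$ on $B(x_j,2)$ and $\Phi^\sharp(x_j)\ge M-t$. Let $D_j$ be the closed disc about $x_j$ of radius $ce^{-t}$, with $c>0$ a small constant. Then $\Phi^\sharp\ge M-t-1$ on $D_j$, and $\Phi\ge M-2t-C$ on $\partial D_j$.
\end{lem}

\subsection{Oscillation on all scales}
Write $d(x)=\dist(x,\C\setminus\Sigma)$. Constants may now depend on a fixed, arbitrarily small $c_0>0$.

\begin{prop}\label{local}
If $d(x)\ge c_0\sqrt n$ and $1\le r\le d(x)/8$, then
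$$\E\,\Omega(B(x,r))^2\le C\log^2(2r).$$
\end{prop}

The idea is that each particle sits near a maximum of the potential of the others, while $\Phi$ is superharmonic between the particles.

\begin{proof}
\emph{Step 1: the whole plane.} The function $\Phi^{(j)}$ is subharmonic off $\Sigma$ and tends to $-\infty$ at infinity. So its maximum $M_j$ is attained on $\Sigma$. By \eqref{lip}, $\Phi^{(j)}\ge M_j-1$ on a disc of fixed radius about a maximum point. On that disc $\zeta\le C$, and on at least half of it $f\ge-C\log n$. Hence
$$\int e^{\beta\Phi^{(j)}-\beta\zeta+f}\ge n^{-C}e^{\beta M_j}.$$
Since $f(y)\le C\log(n+|y|)$ everywhere, conditioning on the other particles gives
$$\Prob^h\bigl(\Phi^{(j)}(x_j)<M_j+\log(n+|x_j|)-t\bigr)\le n^Ce^{-\beta t}\!\int e^{-\beta\zeta}(n+|y|)^Cdy\le n^{C'}e^{-\beta t}.$$

Suppose that none of these $n$ events occurs. The function $\Phi$ is harmonic at $\infty$ and attains its maximum on $\Sigma$. Thus $\sup\Phi\le M_j+\log(n+|x_j|)$. By \eqref{sharp}, $\Phi^\sharp(x_j)\ge\sup\Phi^\sharp-t-C$ for all $j$. Apply Lemma \ref{discs}, and then the minimum principle for $\Phi$ on the complement of $\bigcup D_j$ in the Riemann sphere. This gives $\Omega(\C)\le2t+C$. We conclude that
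\begin{equation}\label{global}
\Prob^h(\Omega(\C)>2t+C)\le n^Ce^{-\beta t},\qquad t\ge0 .
\end{equation}

\emph{Step 2: an exchange identity.} Let $B=B(x,R)$, with $R$ large and $2B\subset\Sigma$. Let $B^\circ$ be $B$ with the discs of radius $1/(8A)$ about the point charges removed. By \eqref{bump}, $\sup_Bf-\inf_{B^\circ}f\le C\log R$. Put
$$\mathcal L(B)=\sum_{x_j\in B}\int_{B^\circ}e^{\beta(\Phi^{(j)}(y)-\Phi^{(j)}(x_j))}\,dy .$$
The integrand is $e^{f(x_j)-f(y)}$ times the ratio of the Gibbs densities after and before moving $x_j$ to $y$. This move preserves $\nu(B)$. Interchanging the variables $x_j$ and $y$, we obtain for every $N$
\begin{equation}\label{exch}
\E\bigl[\mathcal L(B)\,;\,\nu(B)\le N\bigr]\le R^C|B|N .
\end{equation}

\emph{Step 3: passing to a smaller disc.} Let $c_1=\frac\pi8\min_\Sigma\rho$ and fix $p>0$. We claim that
\begin{equation}\label{step}
\Omega(2B)\le c_1R^2\ \text{ and }\ \mathcal L(B)\le R^p\quad\Longrightarrow\quad\Omega(\tfrac14B)\le C_p\log R .
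\end{equation}
Let $y\in B(x,R-1)$. For at least half of the radii in $[\frac12,1]$, the circle about $y$ lies in $B^\circ$. So \eqref{sub} and Jensen's inequality give $\Phi^{(j)}(y)\le\Phi^\sharp(x_j)+C\log R$ for each $x_j\in B$. Add $\log|y-x_j|$ and use \eqref{sharp}. This yields
$$M:=\sup_{B(x,R-3)}\Phi^\sharp\le\Phi^\sharp(x_j)+t,\qquad t=C\log R .$$
Thus Lemma \ref{discs} applies to all particles in $B(x,R-5)$.

Let $y\in\frac14B$ lie outside the resulting discs $D_j$. The function $\Phi+4c_1|\cdot-y|^2$ is superharmonic on $B(y,R/2)\setminus\bigcup D_j$. On the circles $\partial D_j$ it is at least $M-2t-C$. On the remaining part of $\partial B(y,R/2)$ we have $\Phi\ge\Phi^\sharp-t-C$, so there the function is at least
$$M-\Omega(2B)-t-C+c_1R^2\ge M-t-C .$$
Hence $\Phi(y)\ge M-2t-C$. Together with the bound for $\Phi^\sharp$ on the $D_j$, this proves \eqref{step}.

\emph{Step 4: iteration.} Let $R_i=8^{-i}d(x)/2$ and $B_i=B(x,R_i)$, so that $2B_{i+1}=\frac14B_i$. By Lemma \ref{det}, the bound $\Omega(2B_i)\le c_1R_i^2$ implies $\nu(B_i)\le C_0R_i^4$. By \eqref{exch}, we can fix $p$ so that the events
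$$E_i=\{\nu(B_i)\le C_0R_i^4,\ \mathcal L(B_i)>R_i^p\}$$
have probability at most $1/R_i$ when $R_i$ is large. Choose a large $R_*$ such that $C_p\log R\le c_1(R/8)^2$ for $R\ge R_*$. Let $l$ be the last index with $R_l\ge\max(4r,R_*)$.

The event $E_0\cup\{\Omega(\C)>c_1R_0^2\}$ has probability $\bigO(n^{-1/2})$. By \eqref{global} and the Cauchy--Schwarz inequality, it contributes $\bigO(1)$ to $\E\,\Omega(B(x,r))^2$. Off this event we iterate \eqref{step}. If none of $E_1,\dots,E_l$ occurs, then $\Omega(B(x,r))\le C\log R_l\le C'\log(2r)$. If $E_i$ is the first to occur, then $\Omega(B(x,r))\le C\log R_i$. Since $\sum_{i\le l}R_i^{-1}\log^2R_i\le C$, the proof is complete.
\end{proof}

\subsection{Quadratic statistics}
A \emph{bulk disc} is a disc $B(x,R)$ with $R\ge1$ and $d(x)\ge\max(c_0\sqrt n,10^4R)$.

\begin{cor}\label{quad}
Let $B$ be a bulk disc of radius $R$. The one- and two-point intensities of $\nu$ are bounded by a constant on $20B$. Consequently, for $G$ supported in $(20B)^2$,
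\begin{equation}\label{crude}
\E\Bigl|\iint_{\ne}G\,d\mu\,d\mu\Bigr|\le C\|G\|_{L^1}.
\end{equation}
If moreover $G$ is smooth off the diagonal and $|\nabla^jG|\le|x-y|^{-j}$ for $0\le j\le4$, then
\begin{equation}\label{sing}
\E\Bigl|\iint_{\ne}G\,d\mu\,d\mu\Bigr|\le CR^2 .
\end{equation}
For any $G$ satisfying the hypotheses of Lemma \ref{det}(iii) for the disc $20B$,
\begin{equation}\label{smooth}
\E\Bigl|\iint G\,d\mu\,d\mu\Bigr|\le C\log^2(2R)\,\|\Delta_x\Delta_yG\|_* .
\end{equation}
\end{cor}

\begin{proof}
The point charges are nonnegative, so $\Delta_{x_j}(-H)\ge-C$ in the bulk. Thus $e^{-H}$ satisfies a sub-mean inequality on unit discs in each variable, up to a constant factor. The two-point intensity at $(x,y)$ is therefore at most $C\,\E[\nu(B(x,1))\nu(B(y,1))]$. This is bounded, by Lemma \ref{det} and Proposition \ref{local}. The one-point intensity is treated in the same way. The same two results give \eqref{smooth}.

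For \eqref{sing}, use a smooth partition of unity. The part of $G$ near $|x-y|\le2$ is covered by \eqref{crude}. For each dyadic $\lambda\ge1$, the part where $|x-y|$ is comparable to $\lambda$ splits into $\bigO(R^2/\lambda^2)$ pieces. Each piece has support of diameter $\bigO(\lambda)$ and satisfies $\|\Delta_x\Delta_y\cdot\|_*\le C$. By Lemma \ref{det}(iii) and Proposition \ref{local}, their total contribution is at most $CR^2\sum_\lambda\lambda^{-2}\log^2(2\lambda)\le C'R^2$.
\end{proof}

\section{The anisotropy}\label{s3}

For a smooth compactly supported vector field $v$, put
$$\calA[v]=\frac12\iint_{\ne}\frac{(v(x)-v(y))\cdot(x-y)}{|x-y|^2}\,d\mu(x)\,d\mu(y).$$
In this section we prove the following estimate.

\begin{prop}\label{ani}
Let $v$ be supported in a bulk disc $B$ of radius $R$, with $|\nabla^jv|\le R^{-1-j}$ for $0\le j\le3$. Then
$$\E\calA[v]=-\frac14\int\rho\,\dv v+\bigO(R^{-\alpha}).$$
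\end{prop}

\subsection{Area-preserving moves}
Let $T$ be an area-preserving diffeomorphism of $\C$, and let $0\le\chi\le1$ satisfy $\chi\circ T=\chi$. Move each particle $x$ to $Tx$ with probability $\chi(x)$, independently of the others. The corresponding Markov operator is
$$\calT u=\chi\cdot u\circ T+(1-\chi)u .$$
It preserves Lebesgue measure. Assume that all moves take place within a bulk disc of radius $L$. Then $\eps=\calT^*\rho-\rho$ is supported in that disc, has integral zero, and satisfies $|\eps|\le CL/\sqrt n$. We let $\calT\otimes\calT$ act on $g$ as on the function $g(x-y)$ of two variables.

\begin{lem}\label{move}
We have $\E[\calT^{\otimes n}H-H]\ge0$ and
$$\E[\calT^{\otimes n}H-H]=\frac\beta2\,\E\iint_{\ne}(\calT\otimes\calT-1)g\,d\mu\,d\mu-\E\,\nu(\calT f-f)+\bigO(L^6/\sqrt n).$$
\end{lem}

\begin{proof}
All terms are integrable, by Corollary \ref{quad}. Jensen's inequality gives
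$$\int e^{-\calT^{\otimes n}H}\le\int\calT^{\otimes n}e^{-H}=\int e^{-H}.$$
That is, $\E\exp(H-\calT^{\otimes n}H)\le1$. A second use of Jensen's inequality proves the first claim.

Since $V=\mathrm{const}-g*\rho$ on $\Sigma$, expanding $\mu=\nu-\rho$ gives
$$\calT^{\otimes n}H-H=\frac\beta2\iint_{\ne}(\calT\otimes\calT-1)g\,d\mu\,d\mu-\nu(\calT f-f)+\beta(\calT^*\nu-\rho-\tfrac12\eps,\eps).$$
The last pairing equals $-\langle\Phi,\eps\rangle+(\calT^*\nu-\nu-\frac12\eps,\eps)$. By Lemma \ref{det}(i) and Proposition \ref{local}, the first term has expectation $\bigO(L^3\log(2L)/\sqrt n)$. For the second, $|g*\eps|\le CL^3\log(2L)/\sqrt n$ on the disc, which contains $\bigO(L^2)$ particles on average.
\end{proof}

\subsection{Sliding an ellipse}
Let $s\ge1$. For a real $2\times2$ matrix $M$ and a function $a$, define the short-range stress
$$\calS_M(a)=-\frac12\iint_{\ne}a(x)\,M(x-y)\cdot\nabla g^s(x-y)\,d\mu(x)\,d\mu(y).$$
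It is linear in $M$ and vanishes for antisymmetric $M$. For $a$ supported in the bulk, \eqref{crude} gives
\begin{equation}\label{crudeS}
\E|\calS_M(a)|\le C|M|\,s^2\|a\|_{L^1}.
\end{equation}

Let $e(x)=((\re x)^2+4(\im x)^2)^{1/2}$ and $M=\left(\begin{smallmatrix}0&4\\-1&0\end{smallmatrix}\right)$. The maps $\exp(tM)$ preserve area and the norm $e$. The symmetric parts of $M$ and of its conjugate by the rotation through $\pi/4$ span the traceless symmetric matrices.

Let $s$ be large and put $L=s^5$. Choose smooth functions $\chi,\chi_0$ of $e(x)$, with values in $[0,1]$ and $j$th derivatives $\bigO(s^{-j})$, such that
$$\chi=\begin{cases}1,&e\le L-s,\\0,&e\ge L,\end{cases}\qquad\qquad\chi_0=\begin{cases}1,&e\le L-6s,\\0,&e\ge L-5s.\end{cases}$$

\begin{lem}\label{ell}
Suppose that $s^{40}\le C\sqrt n$ and that $B(y,2L)$ is a bulk disc containing no point charge. Then
$$|\E\,\calS_M(\chi_0(\cdot-y))|\le CL^2s^{-1}\log^3L .$$
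The same holds when $e$ and $M$ are rotated through $\pi/4$.
\end{lem}

\begin{proof}
Take $y$ as the origin. We apply Lemma \ref{move} with the cutoff $\chi$ and $T=\exp(tM)$, where $t=\pm1/s$. Call a term \emph{negligible} if its expectation is $\bigO(L^2s^{-2}\log^3L)$. Note that $Ls^3=L^2s^{-2}$. We show that $\calT^{\otimes n}H-H$ equals $-\beta t\,\calS_M(\chi_0)$ up to negligible terms. Its expectation is nonnegative for both signs of $t$, so the lemma will follow.

\emph{One-body terms.} We have $L^6/\sqrt n\le C$. Further,
$$\nu(\calT f-f)=\mu(\calT f-f)+\langle f,\eps\rangle,\qquad \calT f-f=\chi\cdot(f\circ T-f).$$
On $B(0,L+2)$, the bound \eqref{bump} and the absence of point charges show that $f$ has bounded gradient and oscillation $\bigO(\log L)$. They also give $\|\chi\nabla^2f\|_*\le C\log L$. Hence $\langle f,\eps\rangle=\bigO(1)$ and $\|\Delta(\calT f-f)\|_*\le CL\log L$. By Lemma \ref{det}(ii), these terms are negligible.

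\emph{Long range.} In the quadratic term write $g=g_s+g^s$. For $g_s$ we may restore the diagonal. Indeed, there the kernel $(\calT\otimes\calT-1)g_s$ is $\bigO(\log L)$, and it vanishes off the set $\{0<\chi<1\}$, of area $\bigO(Ls)$. We are left with
$$-2\mu\bigl((\calT-1)\Phi_s\bigr)+\iint(\calT-1)\otimes(\calT-1)g_s\,d\mu\,d\mu .$$
Let $\Omega=\Omega(B(0,3L))$. By Lemma \ref{det}(i), $|\nabla^j(\Phi_s-\mathrm{const})|\le C\Omega s^{-j}$ on $B(0,L)$ for $j\le2$. By Lemma \ref{det}(ii), the first term is $\bigO(\Omega^2L^2s^{-2})$, which is negligible.

The kernel of the second term is a signed sum of the four kernels
$$G(x,x')=\chi(x)\chi(x')\,g_s(T^ax-T^bx'),\qquad a,b\in\{0,1\}.$$
Expand $\Delta_x\Delta_{x'}G$, and recall that the derivatives of $\chi$ are supported on a set of area $\bigO(Ls)$. The terms in which $0,1,2,3,4$ derivatives fall on the cutoffs have $\|\cdot\|_*$-norms bounded by constant multiples of
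$$L^2s^{-2},\qquad Ls^{-1},\qquad Ls^{-1}\log L,\qquad L^2s^{-2},\qquad L^2s^{-2}\log L,$$
respectively. By \eqref{smooth}, the second term is negligible too.

\emph{Short range.} The moves preserve $e$, and $e$ is $2$-Lipschitz. So the kernel $(\calT\otimes\calT-1)g^s$ vanishes unless $|e(x)-e(x')|\le2s$ and $e(x)\le L+2s$. Its product with $1-\chi_0(x)$ is therefore supported where $|e(x)-L|\le6s$. Since $\calT$ preserves Lebesgue measure, this product has $L^1$-norm $\bigO(Ls\cdot s^2)$. It is negligible by \eqref{crude}.

Where $\chi_0(x)\ne0$ and the kernel is nonzero, both points move with probability one. The remaining kernel is thus
$$\chi_0(x)\bigl[g^s(Tz)-g^s(z)\bigr]=\chi_0(x)\bigl[t\,Mz\cdot\nabla g^s(z)+t^2E_t(z)\bigr],\qquad z=x-x'.$$
By Taylor's formula in $t$, the function $E_t$ is supported in $|z|\le2s$ and satisfies $|\nabla^jE_t(z)|\le C|z|^{-j}$ for $0\le j\le4$. By \eqref{sing}, it contributes $\bigO(t^2L^2)$, which is negligible. The term linear in $t$ contributes $-\beta t\,\calS_M(\chi_0)$.
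\end{proof}

\subsection{Proof of Proposition \ref{ani}}
Put $s=R^{1/40}$. The kernel of $\calA[v]$ is $-\frac12(v(x)-v(y))\cdot\nabla g(x-y)$, and we split $g=g_s+g^s$.

The kernel $G$ obtained from $g_s$ is smooth and vanishes on the diagonal. It is harmonic in each variable outside $3B$, and
$$|\Delta_x\Delta_yG|\le CR^{-2}(s+|x-y|)^{-4}.$$
By \eqref{smooth}, it contributes $\bigO(s^{-2}\log^2(2R))$. In the kernel obtained from $g^s$, replace $v(x)-v(y)$ by $Dv(x)(x-y)$. By \eqref{crude}, the error is $\bigO(s^3/R)$. For bounded $R$ the proposition now follows from \eqref{crudeS}, so assume that $R$ is large.

Write the symmetric part of $Dv$ as that of $a_0I+a_1M_1+a_2M_2$. Here $a_0=\frac12\dv v$, and $M_1,M_2$ are the two matrices in Lemma \ref{ell}. It remains to estimate $\calS_I(a_0)$ and the $\calS_{M_i}(a_i)$.

The function $\vartheta(z)=-z\cdot\nabla g^s(z)=1+z\cdot\nabla g_s(z)$ is smooth on the scale $s$, is supported in $|z|\le s$, and has $\vartheta(0)=1$. Hence
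$$\calS_I(a_0)=\frac12\iint a_0(x)\vartheta(x-y)\,d\mu\,d\mu-\frac12\nu(a_0).$$
By \eqref{smooth} and Lemma \ref{det}(ii),
$$\E\,\calS_I(a_0)=-\frac14\int\rho\,\dv v+\bigO(s^{-2}\log^2R).$$

For $i=1,2$, let $\tilde\chi=\chi_0/\int\chi_0$, with the corresponding orientation of the ellipse. We have $\|a_i-a_i*\tilde\chi\|_{L^1}\le CL/R$. So \eqref{crudeS} gives
$$\E\,\calS_{M_i}(a_i)=\int a_i(y)\,\E\,\calS_{M_i}(\tilde\chi(\cdot-y))\,dy+\bigO(s^2L/R).$$
By \eqref{crudeS} again, the points $y$ within distance $2L$ of a point charge contribute $\bigO(s^2L^2/R^2)$. By Lemma \ref{ell}, the other points contribute $\bigO(s^{-1}\log^3R)$. All the errors are $\bigO(R^{-\alpha})$. \qed

\section{Limit Ward identity}\label{s4}

A \emph{dipole} is a bump of integral zero whose supporting disc is a bulk disc, and remains one when doubled.

\begin{prop}\label{ward}
If $h$ is admissible and $b$ is a dipole of radius $R$, then
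$$\E^h\langle\Phi,b\rangle=\kappa\langle\log\rho,b\rangle+\frac1\beta(b,h)+\bigO(R^{-\alpha}).$$
\end{prop}

\begin{proof}
Use real coordinates $(\xi_1,\xi_2)$ centred at the disc. Let $b_1(\xi_1)=\int b\,d\xi_2$, and let $\eta$ be a fixed smooth probability density on $[-1,1]$, rescaled to $[-R,R]$. Define
$$v=\frac1\rho\Bigl(\eta(\xi_2)\int_{-\infty}^{\xi_1}b_1,\ \int_{-\infty}^{\xi_2}\bigl(b(\xi_1,\tau)-b_1(\xi_1)\eta(\tau)\bigr)d\tau\Bigr).$$
Then $\dv(\rho v)=b$, the field $v$ is supported in the doubled disc, and $|\nabla^jv|\le CR^{-1-j}$ for $j\le3$.

In the bulk, the density $e^{-H}$ has an integrable weak gradient in each variable. Integration by parts gives Ward's identity
$$\E\Bigl[\nu(\dv v)+\nu(v\cdot\nabla f)+\beta\sum_jv(x_j)\cdot\nabla\Phi^{(j)}(x_j)\Bigr]=0 .$$
Writing $\nu=\rho+\mu$ and symmetrizing, we find
$$\sum_jv(x_j)\cdot\nabla\Phi^{(j)}(x_j)=\int\rho\,v\cdot\nabla\Phi+\calA[v]=-\langle\Phi,b\rangle+\calA[v].$$
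Also $\int\rho\,\dv v=\langle\log\rho,b\rangle$ and $\int\rho\,v\cdot\nabla f=(b,h)$.

By Proposition \ref{ani}, it remains to show that $\E\mu(\dv v+v\cdot\nabla f)=\bigO(R^{-\alpha})$. Write $f=f_1-\sum\gamma g^1(\cdot-w)$, where the sum runs over the point charges and $f_1$ is the potential of a sum of bumps. By \eqref{bump},
$$\|\Delta(\dv v+v\cdot\nabla f_1)\|_*\le C/R .$$
So this part contributes $\bigO(R^{-1}\log(2R))$. The singular part contributes $\bigO(1/R)$, because $\nabla g^1$ is integrable and the one-point intensity is bounded.
\end{proof}

The errors can be summed over scales.

\begin{cor}\label{expo}
Let $b$ be a sum of dipoles of radii at least $r$, with boundedly many radii in each dyadic interval. Suppose that $h+tb$ is admissible for $0\le t\le1$. Then
$$\log\E^he^{\langle\Phi,b\rangle}=\kappa\langle\log\rho,b\rangle+\frac1\beta\bigl(b,h+\tfrac12b\bigr)+\bigO(r^{-\alpha}).$$
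\end{cor}

\begin{proof}
The left side equals $\int_0^1\E^{h+tb}\langle\Phi,b\rangle\,dt$. Apply Proposition \ref{ward} to each dipole.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Take $h=\sum\gamma_a\delta_{w_a}$ and $b=\frac t{2\pi}\Delta u_R$ in Corollary \ref{expo}. Then $g*b=-tu_R$. Hence $\langle\Phi,b\rangle=t\mu(u_R)$, $(b,h)=-t\sum\gamma_au_R(w_a)$ and $(b,b)=\frac{t^2}{2\pi}\int|\nabla u|^2$.
\end{proof}

\section{Reduction to local observables}\label{s5}

Fix $z_*\in K$ and a small $c>0$. Put $D=c\sqrt n$, $\psi=\varphi_{D,\sqrt nz_*}$ and $\Gamma=\sum\gamma_a$. We use the reference measure $\Prob^*=\Prob^{\Gamma\psi}$, which does not depend on $w$. For $r\ge1$ define
$$u_{a,r}(y)=r^{-\gamma_a^2/(2\beta)}\rho(y)^{\kappa\gamma_a}e^{\gamma_a(\Phi-\Phi_r)(y)} .$$
We have
\begin{equation}\label{loc}
e^{\gamma_a(\Phi-\Phi_r)(y)}=e^{\gamma_a(g^r*\rho)(y)}\prod_je^{-\gamma_ag^r(x_j-y)}.
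\end{equation}
So $u_{a,r}(y)$ is a continuous function of the configuration which depends only on the particles in $B(y,r)$. It is bounded by a constant depending on $r$. For a normalizing constant $c_n$, put
$$F_n(w)=c_n^{-1}Z_n(w)\prod_{a<b}|w_a-w_b|^{\gamma_a\gamma_b/\beta}.$$

\begin{prop}\label{fact}
One can choose $c_n$, independently of $w$ and $r$, such that
$$\log F_n(w)=\log\E^*\prod_au_{a,r}(w_a)+\bigO\bigl(r^{-\alpha}+r/\sqrt n\bigr)$$
whenever $1\le r\le D$, $w\in(\sqrt nK)^k$ and $\min_{a<b}|w_a-w_b|\ge2r$.
\end{prop}

\begin{proof}
Let $h_0=\sum\gamma_a\delta_{w_a}$ and $h_r=\sum\gamma_a\varphi_{r,w_a}$. Put
$$h=\Gamma\psi+h_0-h_r,\qquad b=h_r-\Gamma\psi .$$
Then $h+b=h_0$, and therefore
\begin{equation}\label{split}
Z_n(w)=\E_ne^{\Gamma\langle\Phi,\psi\rangle}\cdot\E^*e^{\sum\gamma_a(\Phi-\Phi_r)(w_a)}\cdot\E^he^{\langle\Phi,b\rangle}.
\end{equation}

We can pass from $\varphi_{r,w_a}$ to $\varphi_{D,w_a}$ by repeatedly doubling the radius, with one last smaller step. Since $K$ is compact and connected, we can then reach $\psi$ by boundedly many translations of length at most $D$. For $c$ small, the successive differences are dipoles. So Corollary \ref{expo} applies to the last factor in \eqref{split}. Its main terms are
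\begin{align}
\langle\log\rho,b\rangle&=\sum_a\gamma_a\log\rho(w_a)-\Gamma\langle\log\rho,\psi\rangle+\bigO(r/\sqrt n),\label{m1}\\
(b,h+\tfrac12b)&=(h_r,h_0-\tfrac12h_r)-\tfrac12\Gamma^2(\psi,\psi)+\Gamma(\psi,h_r-h_0).\label{m2}
\end{align}
The last term in \eqref{m2} is $\bigO(r/\sqrt n)$, by \eqref{bump}. So far we have not used the separation of the points. If they are $2r$-separated, the mean value property gives
$$(h_r,h_0-\tfrac12h_r)=-\sum_{a<b}\gamma_a\gamma_b\log|w_a-w_b|+\sum_a\gamma_a^2\bigl(c_\varphi-\tfrac12\log r\bigr),$$
where $c_\varphi$ depends only on $\varphi$. Collect in $c_n$ all the factors which are independent of $w$ and $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Use \eqref{split}, \eqref{m1} and \eqref{m2} with $r=1$. For arbitrary $w$,
$$(h_1,h_0-\tfrac12h_1)=-\sum_{a<b}\gamma_a\gamma_b\log(1+|w_a-w_b|)+\bigO(1).$$
The middle factor in \eqref{split} is bounded above, by \eqref{loc}. Since $g^1$ is integrable and the one-point intensity is bounded, $\E^*(\Phi-\Phi_1)(w_a)\ge-C$. By Jensen's inequality, that factor is also bounded below by a positive constant.
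\end{proof}

\section{The thermodynamic limit}\label{s6}

\subsection{Localized translations}
We show that a bounded part of the configuration can be translated, with distant particles held fixed, at a small cost in total variation.

\begin{lem}\label{mw}
Fix $\ell\ge1$ and let $R$ be large. For each $\tau\in\C$ with $|\tau|\le\ell$ there is an area-preserving diffeomorphism $T$ such that $T^{\pm1}x=x\pm\tau$ for $|x|\le\sqrt R/2$ and $Tx=x$ for $|x|\ge R$. Moreover, if the origin is placed at any points $y_n\in\sqrt nK$ and $T$ acts on all particles, then
$$\limsup_{n\to\infty}\|T_*\Prob^*-\Prob^*\|_{TV}\le C_\ell(\log R)^{-1/2}.$$
\end{lem}

\begin{proof}
Constants in this proof depend on $\ell$. Put $\Lambda=\log R$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Fix a smooth function $\chi_1$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Let $\lambda$ be the linear function with $\nabla^\perp\lambda=\tau$, and put
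$$v=\nabla^\perp\bigl(\chi_1(\log|x|/\Lambda)\,\lambda(x)\bigr).$$
This field is divergence free. It equals $\tau$ on $B(0,\sqrt R)$ and vanishes outside $B(0,R)$. Also $|v|\le C$ and $|\nabla^jv|\le C_j\Lambda^{-1}\langle x\rangle^{-j}$ for $j\ge1$.

Let $T_t$ be the flow of $v$, let $T=T_1$, and write $T_{\pm1}x=x+p_\pm(x)$. We have $\langle T_tx\rangle\asymp\langle x\rangle$ for $|t|\le1$, and
$$p_++p_-=\int_{-1}^1(1-|t|)\,((v\cdot\nabla)v)\circ T_t\,dt .$$
Differentiating the flow equation and this identity gives
\begin{equation}\label{pb}
|\nabla^jp_\pm|\le\frac{C_j}{\Lambda\langle x\rangle^j}\quad(j\ge1),\qquad
|\nabla^j(p_++p_-)|\le\frac{C_j}{\Lambda\langle x\rangle^{1+j}}\quad(j\ge0).
\end{equation}

Since $T_{\pm1}$ preserves area, the relative entropy of $(T_{\pm1})_*\Prob^*$ with respect to $\Prob^*$ is $\mathcal E_\pm=\E^*[H\circ T_{\pm1}-H]\ge0$. By Pinsker's inequality, it suffices to prove $\limsup_n(\mathcal E_++\mathcal E_-)\le C/\Lambda$.

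Using complex division, set
$$\sigma_\pm(x,y)=\frac{p_\pm(x)-p_\pm(y)}{x-y},\qquad J_\pm=\re\bigl(\sigma_\pm-\log(1+\sigma_\pm)\bigr).$$
Then $|\sigma_\pm|\le C/\Lambda$, and $g(T_{\pm1}x-T_{\pm1}y)-g(x-y)=-\re\sigma_\pm+J_\pm$. Apply Lemma \ref{move} with $\chi\equiv1$. Here $|\nabla f|\le C/\sqrt n$, so for fixed $R$ and $n\to\infty$,
\begin{equation}\label{ent}
\mathcal E_++\mathcal E_-=-\beta\,\E^*\calA[p_++p_-]+\frac\beta2\sum_\pm\E^*\iint_{\ne}J_\pm\,d\mu\,d\mu+o(1).
\end{equation}

Split $p_++p_-$ into pieces supported where $\langle x\rangle\asymp2^i$. By \eqref{pb}, Proposition \ref{ani} applies to each piece after multiplication by $\Lambda/C$. Its main term tends to zero with $1/n$, because $\rho$ tends to a constant on $B(0,R)$ up to $\bigO(R/\sqrt n)$. So the first term in \eqref{ent} is at most $C\Lambda^{-1}\sum_{i\ge0}2^{-i\alpha}+o(1)$.

For the second term write $J=J_\pm$. Let $\vartheta$ be a smooth function of $|x-y|/\langle x\rangle$ which equals $1$ below $\frac14$ and $0$ above $\frac12$. Since $J$ is of second order in $\sigma_\pm$, \eqref{pb} gives
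$$|\nabla^j(\vartheta J)|\le C\Lambda^{-2}\langle x\rangle^{-2}|x-y|^{-j},\qquad 0\le j\le4 .$$
By \eqref{sing}, each dyadic range of $\langle x\rangle$ contributes $\bigO(\Lambda^{-2})$. There are $\bigO(\Lambda)$ such ranges, so $\vartheta J$ contributes $\bigO(1/\Lambda)$.

The kernel $G=(1-\vartheta)J$ is smooth, and it is harmonic in each variable outside $B(0,10R)$. Let $N=\max(\langle x\rangle,\langle y\rangle)$. On the support of $G$ we have $|x-y|\ge cN$. We also have $N\ge\sqrt R/2$ there, since $p_\pm$ is constant on $B(0,\sqrt R/2)$. From $|p_\pm|\le C$ and \eqref{pb} we get
$$|\Delta_x\Delta_yG|\le CN^{-2}\langle x\rangle^{-2}\langle y\rangle^{-2},\qquad\|\Delta_x\Delta_yG\|_*\le C\Lambda^2/R .$$
By \eqref{smooth}, $G$ contributes $\bigO(\Lambda^4/R)$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Move the origin to $\sqrt nz_0$. By \eqref{sub} and Theorem \ref{t1}, for $w$ in a fixed compact set,
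$$\E_n\prod_a\sup_{B(w_a,2)}e^{\gamma_a\Phi}\le C\int_{\prod B(w_a,3)}Z_n\le Cc_n .$$
With \eqref{lip}, this shows that the functions $Z_n/c_n$ are locally uniformly bounded and H\"older continuous. Precompactness follows.

Consider a subsequence along which $Z_n/c_n\to Z_\infty$. Then $F_n\to F_\infty$, where $F_\infty=Z_\infty\prod_{a<b}|w_a-w_b|^{\gamma_a\gamma_b/\beta}$. The one-point intensity is bounded, so along a further subsequence the law of $\nu$ under $\Prob^*$ converges to the law $\Prob_\infty$ of a point process. Applying Lemma \ref{mw} to bounded continuous local functions and letting $R\to\infty$, we see that $\Prob_\infty$ is translation invariant.

Fix $r$. The deterministic factors in $u_{a,r}(y)$ converge to constants independent of $y$. Denote the resulting bounded stationary fields by $u_a(y)$, and put $\mathsf m_r(w)=\E_\infty\prod_au_a(w_a)$. By Proposition \ref{fact}, for $2r$-separated $w$,
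\begin{equation}\label{lim}
F_\infty(w)=e^{\bigO(r^{-\alpha})}\,\mathsf m_r(w).
\end{equation}

Let $u_a^\ell(y)$ be the average of $u_a$ over $B(y,\ell)$. Suppose that the $w_a$ are $2R$-separated, with $R$ large compared with $\ell$ and $r$. The map in Lemma \ref{mw}, centred at $w_a$, translates the argument of the $a$th factor and leaves the other factors unchanged. Use it for each $a$ in turn and average over the translations. This gives
$$\Bigl|\mathsf m_r(w)-\E_\infty\prod_au_a^\ell(w_a)\Bigr|\le C_{r,\ell}(\log R)^{-1/2}.$$
By the mean ergodic theorem, $u_a^\ell(y)$ converges in $L^2(\Prob_\infty)$ as $\ell\to\infty$ to a translation invariant variable $\bar u_a$. By stationarity, the convergence is uniform in $y$. Letting first $R\to\infty$ and then $\ell\to\infty$, we conclude that $\mathsf m_r(w)\to\E_\infty\prod_a\bar u_a$ as the minimal separation tends to infinity.

By Theorem \ref{t1}, the upper and lower limits of $F_\infty$ in this regime are positive and finite. By \eqref{lim}, their ratio is $e^{\bigO(r^{-\alpha})}$. Since $r$ is arbitrary, they are equal. \qed

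\section{Proof of Theorem \ref{t4}}\label{s7}

We apply the preceding results to a compact connected set $K'\subset\Int S$ containing $K$ in its interior. Take $c$ so small that all the configurations below lie in $(\sqrt nK')^k$.

We have $\gamma_a\gamma_b/\beta=2q_aq_b/m$ and $\im\partial\log|z|=\frac12d\arg z$. Hence, for every braid $\br'$ in $(\sqrt nK')^k$,
\begin{equation}\label{err}
\Theta_n(\br')-\Theta_*(\br')=\int_{\br'}\im\partial\log F_n .
\end{equation}
The function $\log F_n$ is smooth off the diagonals. By Theorem \ref{t1}, it is bounded uniformly in $n$ on configurations whose separation is bounded below. Also $\Theta_*(x+R\br_\xi)=\Theta_*(\br)$, by homotopy invariance.

\subsection{Rotations}
For a rigid rotation, the integrand in \eqref{err} is a radial derivative:
$$\Theta_n(x+R\br)-\Theta_*(\br)=\frac\theta2\,R\frac{\partial}{\partial R}\int_0^1\log F_n(x+R\br(t))\,dt .$$
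Integration against $dR/R$ leaves two bounded boundary terms. This proves (a).

\subsection{General braids}
Apply \eqref{err} to $x+R\br_\xi$ and integrate against $\varpi(\xi)\,d\xi$. For each $t$, substitute $w=\br_\xi(t)$ and integrate by parts in $w$. We obtain
\begin{equation}\label{weak}
\overline\Theta_n(x,R)-\Theta_*(\br)=\int_{\C^k}\log F_n(x+Rw)\,\omega(w)\,dw .
\end{equation}
Here $\omega$ is smooth, has compact support away from the diagonals, and is independent of $n$, $x$ and $R$. The same computation with a constant in place of $\log F_n$ shows that $\int\omega=0$. Statement (b) now follows from Theorem \ref{t2}.

We turn to (c), and fix $\eta>0$. We may discard boundedly many scales and assume that $n$ is large in terms of $\eta$. Put $\mathsf m(w)=\E^*\prod_au_{a,r}(w_a)$. By Proposition \ref{fact}, we can fix $r$ so that, for all large $R$, replacing $F_n$ by $\mathsf m$ changes \eqref{weak} by at most $\eta/4$. The relevant values of $\mathsf m$ lie in a fixed compact subinterval of $(0,\infty)$. At a further cost of $\eta/4$, we replace the logarithm by a polynomial. Its constant term integrates to zero.

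For $j\ge1$ we have
$$\mathsf m(w)^j=\E\prod_aU_{a,j}(w_a),$$
where $U_{a,j}$ is the product of the fields $u_{a,r}$ evaluated on $j$ independent samples of $\Prob^*$. We extend $U_{a,j}$ by zero outside $\sqrt nK'$. These finitely many fields are bounded uniformly in $n$.

Next approximate $\omega$ in $L^1$ by a finite sum of products $\omega_1\otimes\dots\otimes\omega_k$ of smooth functions supported in a fixed disc. We can arrange that every product has a factor of integral zero. To do so, write each factor as a multiple of $\varphi$ plus a function of integral zero, and expand. The total coefficient of $\varphi^{\otimes k}$ is close to $\int\omega=0$, so that term can be dropped. We choose the approximation so that it costs another $\eta/4$.

It follows that $|\overline\Theta_n(x,R)-\Theta_*(\br)|$ is at most $3\eta/4$ plus a fixed finite sum of terms
$$Y_R(x)=C\,\E\Bigl|\int_\C U(x+Ry)\,\omega_0(y)\,dy\Bigr|,$$
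where $U$ is one of the fields $U_{a,j}$ and $\omega_0$ is a test function of integral zero. For such a function, $\sum_{R\text{ dyadic}}|\hat\omega_0(R\xi)|^2$ is bounded uniformly in $\xi$. By Plancherel's theorem,
$$\sum_{R\text{ dyadic}}\frac1n\int_\C Y_R(x)^2\,dx\le\frac Cn\,\E\int_\C U^2\le C(\eta).$$
By the Cauchy--Schwarz and Chebyshev inequalities, the average of the finite sum over $\sqrt nK$ exceeds $\eta/4$ for only a bounded number of dyadic $R$. This proves (c). \qed

\begin{thebibliography}{99}

\bibitem{A} Y. Ameur, \emph{Repulsion in low temperature $\beta$-ensembles}, Comm. Math. Phys. \textbf{359} (2018).

\bibitem{AC} Y. Ameur, J. Cronvall, \emph{On fluctuations of Coulomb systems and universality of the Heine distribution}, arXiv:2411.10288.

\bibitem{AHM} Y. Ameur, H. Hedenmalm, N. Makarov, \emph{Random normal matrices and Ward identities}, Ann. Probab. \textbf{43} (2015).

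\bibitem{AKS} Y. Ameur, N.-G. Kang, S.-M. Seo, \emph{The random normal matrix model: insertion of a point charge}, Potential Anal. \textbf{58} (2023).

\bibitem{AS} S. Armstrong, S. Serfaty, \emph{Local laws and rigidity for Coulomb gases at any temperature}, Ann. Probab. \textbf{49} (2021).

\bibitem{ASW} D. Arovas, J. R. Schrieffer, F. Wilczek, \emph{Fractional statistics and the quantum Hall effect}, Phys. Rev. Lett. \textbf{53} (1984).

\bibitem{BBDF} S. Bachmann, A. Bols, W. De Roeck, M. Fraas, \emph{Rational indices for quantum ground state sectors}, J. Math. Phys. \textbf{62} (2021).

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, \emph{The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem}, Adv. Theor. Math. Phys. \textbf{23} (2019).

\bibitem{BDHK} P. Bourgade, G. Dubach, L. Hartung, A. Keles, \emph{Fisher--Hartwig asymptotics for non-Hermitian normal matrices}, preprint.

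\bibitem{BL} J. Boursier, T. Lebl\'e, \emph{Existence of a fluid phase for the two-dimensional one-component plasma}, arXiv:2611.17174.

\bibitem{Ca} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. \textbf{4} (1998).

\bibitem{CL} G. Cipolloni, B. Landon, \emph{Gaussian multiplicative chaos for i.i.d. matrices}, arXiv:2605.29962.

\bibitem{FP} J. Fr\"ohlich, C. Pfister, \emph{On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems}, Comm. Math. Phys. \textbf{81} (1981).

\bibitem{GM} S. M. Girvin, A. H. MacDonald, \emph{Off-diagonal long-range order, oblique confinement, and the fractional quantum Hall effect}, Phys. Rev. Lett. \textbf{58} (1987).

\bibitem{H} B. I. Halperin, \emph{Statistics of quasiparticles and the hierarchy of fractional quantized Hall states}, Phys. Rev. Lett. \textbf{52} (1984).

\bibitem{LLZ} G. Lambert, T. Lebl\'e, O. Zeitouni, \emph{Law of large numbers for the maximum of the two-dimensional Coulomb gas potential}, arXiv:2303.09912.

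\bibitem{LLR} G. Lambert, D. Lundholm, N. Rougerie, \emph{Quantum statistics transmutation via magnetic flux attachment}, Probab. Math. Phys. \textbf{4} (2023).

\bibitem{La} R. B. Laughlin, \emph{Anomalous quantum Hall effect: an incompressible quantum fluid with fractionally charged excitations}, Phys. Rev. Lett. \textbf{50} (1983).

\bibitem{Le} T. Lebl\'e, \emph{DLR equations, number-rigidity and translation-invariance for the two-dimensional one-component plasma}, preprint (2024).

\bibitem{LS} T. Lebl\'e, S. Serfaty, \emph{Fluctuations of two dimensional Coulomb gases}, Geom. Funct. Anal. \textbf{28} (2018).

\bibitem{P} L. Peilen, \emph{On the maximum of the potential of a general two-dimensional Coulomb gas}, arXiv:2403.00670.

\bibitem{ST} E. B. Saff, V. Totik, \emph{Logarithmic potentials with external fields}, Springer, 1997.

\bibitem{S} S. Serfaty, \emph{Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{59} (2023).

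\bibitem{T1} E. Thoma, \emph{Overcrowding and separation estimates for the Coulomb gas}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem{T2} E. Thoma, \emph{A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits}, arXiv:2501.02733.

\end{thebibliography}

\end{document}
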